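\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{{\rm E}}
\renewcommand{\P}{{\rm P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Sp}{{\mathbb S}^1}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{The Boltzmann--Grad limit of the Vicsek model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the standard Vicsek model at low density, with the noise scaled so that it competes with alignment. We prove that it has a closed kinetic limit if and only if the ratio of the step length to the interaction radius tends to infinity. In that case the limit is the spatially inhomogeneous Bertin--Droz--Gr\'egoire equation with Maxwellian collision rate and angular diffusion. All marginals converge in total variation for as long as the solution stays bounded. For homogeneous data this covers all kinetic times and gives the flocking threshold $\eta^2=24(4-\pi)\rho r^2$. When the ratio stays bounded, aligned pairs remain bound for a kinetic time, and no autonomous equation for the one-particle distribution describes the limit.
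\end{abstract}

\section{Introduction}

This paper is concerned with the derivation of a Boltzmann equation from the Vicsek model \cite{Vicsek}. In this model, particles move in the plane at constant speed. At each time step, every particle takes the mean direction of the particles within a distance $r$, up to a random error of size $\eta$. Bertin, Droz and Gr\'egoire (BDG) \cite{BDG} proposed to describe such systems at low density by a Boltzmann equation in which two colliding particles leave along their mean direction. Many continuum theories of flocking start from this equation \cite{PBGC}.

Carlen, Degond and Wennberg \cite{CDW} began the mathematical justification of this description. They derived the homogeneous BDG equation, with a collision rate independent of the velocities (the Maxwellian case), from a Kac process. There the particles have no positions and the colliding pairs are drawn at random. In the Vicsek model the pairs are selected by the motion, and two particles which have aligned tend to stay together. The question is whether a Boltzmann equation survives this effect.

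We answer it in the dilute scaling in which noise and alignment act on the same time scale. The answer depends on the ratio of the distance $\eps$ travelled in one step to the radius $r$. If $\eps/r\to\infty$, however slowly, the model converges to the inhomogeneous Maxwellian BDG equation with angular diffusion, on every time interval on which the solution is bounded (Theorem \ref{thm_main}). If $\eps/r$ stays bounded, the one-particle distribution obeys no closed equation in the limit (Theorem \ref{thm_fail}). Thus the Maxwellian rate, adopted in \cite{CDW} as a simplification, is the one that the Vicsek model produces. The rate proportional to the relative speed, used in \cite{BDG}, does not arise in this scaling.

The reason can be seen from the time scales. Let $\rho$ be the number density, and take $\eps\ge r$. A particle meets a new partner every $1/(\pi\rho r^2)$ steps, and the noise turns it by an angle of order one in $\eta^{-2}$ steps. These numbers are comparable in our scaling. Inside an aligned pair, the relative angle is reset at every step. The separation is then a random walk with steps of size $\eps\eta$, and it needs $(r/\eps)^2\eta^{-2}$ steps to reach $r$. A collision therefore lasts a fraction $(r/\eps)^2$ of the kinetic time, whatever the density.

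This picture is due to Ihle. Assuming molecular chaos, he obtained a kinetic equation for $\eps\gg r$ and computed the low density threshold \cite{Ihle1,Ihle2}. From measurements of collision times, he argued in \cite{Ihle2} that a Boltzmann equation cannot be accurate near the threshold when $\eps\ll r$. Numerical and formal studies of the correlations and clusters include \cite{TWF,ChouIhle,PB,IBKL}. The rigorous kinetic limits of Vicsek-type systems known to us concern mean-field or moderate interactions, in which each particle has a diverging number of neighbors \cite{BCC,BDM,Diez}, or random pair selection \cite{CDW}.

For classical gases, the Boltzmann--Grad limit was proved for short times by Lanford \cite{Lanford} and on the lifespan of a regular solution by Deng, Hani and Ma \cite{DHM}. Short-range potentials are treated in \cite{OpenAI,DJW}, and stochastic collisions in \cite{Rez}. These results do not cover the Vicsek dynamics, whose collisions are irreversible and can last a diverging number of steps. As in \cite{DHM}, we cut time into short windows, but we do not expand in collision histories. We follow a large set of particles whose empirical measure is dominated by the kinetic solution, and the noise restores their microscopic randomness in each window. Nothing is assumed about the other particles. A cavity argument, that is, a comparison with the system in which one or two particles are removed, shows that the damage they cause is proportional to their number. Gronwall's lemma then closes the estimate.

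Section \ref{sec_model} presents the model, the scaling and the kinetic equation. Section \ref{sec_chaos} proves the convergence theorem and applies it to the flocking threshold. Section \ref{sec_fail} treats bounded $\eps/r$, and Section \ref{sec_conc} concludes.

\section{The Vicsek model and the BDG equation}\label{sec_model}

\subsection{The particle system}

There are $N$ particles with states $z_i=(x_i,\theta_i)$ in ${\mathbb X}={\mathbb T}^2\times\Sp$, where ${\mathbb T}^2={\mathbb R}^2/{\mathbb Z}^2$ and $\Sp={\mathbb R}/2\pi{\mathbb Z}$. The number density is therefore $\rho=N$. With $e(\theta)=(\cos\theta,\sin\theta)$, the dynamics is
\begin{equation}\label{vicsek}
\begin{split}
\theta_i(n+1)&={\rm Arg}\Big(\sum_{j:\ |x_j(n)-x_i(n)|\le r}e(\theta_j(n))\Big)+\eta\,\xi_i(n),\\
x_i(n+1)&=x_i(n)+\eps\,e(\theta_i(n+1)).
\end{split}
\end{equation}
The $\xi_i(n)$ are independent and uniform on $[-\frac12,\frac12]$. If the sum vanishes, its argument is taken to be $\theta_i(n)$. This is the standard model, with angular noise and forward update. Step $n$ corresponds to the kinetic time $t=n\eps$.

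Two distinct particles are {\em in contact} when their distance is at most $r$. For a set of labels $I$, the {\em subsystem} $I$ is the solution of (\ref{vicsek}) for these particles alone, with the same initial states and noises. Up to and including the first step at which $I$ has a contact with its complement, the full system coincides with the union of these two subsystems. The subsystem $\{i\}$ is the {\em free path} $Z_i=(X_i,\Theta_i)$. A free step preserves Lebesgue measure on ${\mathbb X}$, so it preserves upper bounds on densities.

For two particles, the headings can be written down. Lift the free headings to ${\mathbb R}$ so that they differ by less than $\pi$ at the first contact. If $n'$ is the last contact strictly before $n$, induction gives
\begin{equation}\label{pair}
\theta_1(n)=\Theta_1(n)-\tfrac12(\Theta_1-\Theta_2)(n'),\qquad
\theta_2(n)=\Theta_2(n)+\tfrac12(\Theta_1-\Theta_2)(n'),
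\end{equation}
provided these lifted headings differ by less than $\pi$ at each contact before $n$.

\subsection{The scaling}

Let ${\cal A}$ be the area of $B(0,r)\setminus B(y,r)$ for $|y|=2\eps$. It bounds the area of the relative positions which produce a new contact in one step. It is comparable to $\min(r^2,\eps r)$, and equals $\pi r^2$ when $\eps\ge r$. Throughout the paper, limits are taken along a sequence of parameters such that
\begin{equation}\label{scaling}
\eps\to0,\qquad r\to0,\qquad \frac{N{\cal A}}{\eps}\to\alpha\in(0,\infty),\qquad\frac{\eta^2}{24\,\eps}\to D\in(0,\infty).
\end{equation}
It follows that $N\to\infty$ and $N\pi r^2\to0$.

By Donsker's theorem, a free path converges to the diffusion ${\rm d}x=e(\theta)\dd t$, ${\rm d}\theta=\sqrt{2D}\dd B$. We denote by $S_t$ its semigroup on densities and by $S_t^*$ the adjoint. Both are contractions in $L^1$ and $L^\infty$. By H\"ormander's theorem \cite{Hormander}, the transition density $p_t(z,z')$ is smooth on ${\mathbb X}^2$ for $t>0$.

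\subsection{The kinetic equation}

Let ${\rm mid}(\theta,\theta')={\rm Arg}(e(\theta)+e(\theta'))$. The Maxwellian BDG equation with angular diffusion is
\begin{equation}\label{bdg}
\partial_tf+e(\theta)\cdot\nabla_xf=D\,\partial_\theta^2f+\alpha\,Q(f),
\end{equation}
where
$$Q(f)=Q_+(f)-f\int_{\Sp}f\dd\theta',\qquad Q_+(f)(x,\theta)=2\int_{-\pi/2}^{\pi/2}f(x,\theta+u)f(x,\theta-u)\dd u .$$
At each $x$, the gain term $Q_+(f)$ is the image of $f\otimes f$ under mid. If $0\le f,g\le M$, then
\begin{equation}\label{lip}
\|Q(f)-Q(g)\|_1\le8\pi M\|f-g\|_1 .
\end{equation}
A {\em bounded solution} on $[0,T]$ is a uniformly bounded family of probability densities, continuous in $L^1$, with $f(t)=S_tf(0)+\alpha\int_0^tS_{t-s}Q(f(s))\dd s$. Since $Q$ is locally Lipschitz in $L^\infty$, each bounded initial density has a unique bounded solution for some $T>0$. If it does not depend on $x$, then $\|Q_+(f)\|_\infty\le2\|f\|_\infty$, and $T$ is arbitrary.

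\section{Propagation of chaos}\label{sec_chaos}

\subsection{Definition and statement}

\begin{definition}
Symmetric probability measures $F_N$ on ${\mathbb X}^N$ are {\em $f$-chaotic} if, for each $k$, the $k$-particle marginal $F_N^{(k)}$ converges weakly to $f^{\otimes k}$.
\end{definition}

This holds if and only if the empirical measure converges to $f$ weakly, in probability \cite[Proposition I.2.2]{Sznitman}. We write $\|\cdot\|$ for the total variation norm of a measure, and $F_N(t)$ for the law of (\ref{vicsek}) at step $\fl{t/\eps}$.

\begin{theorem}\label{thm_main}
Assume (\ref{scaling}) and $\eps/r\to\infty$. Let $f$ be a bounded solution of (\ref{bdg}) on $[0,T]$. Suppose that $F_N(0)$ is $f(0)$-chaotic, and that under $F_N(0)$ the conditional density of $z_1$ given $z_2,\dots,z_N$ is bounded uniformly in $N$. Then, for every $t\in(0,T]$ and every $k\ge1$,
$$\big\|F_N^{(k)}(t)-f(t)^{\otimes k}\big\|\to0 .$$
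\end{theorem}

The hypotheses hold in particular for $F_N(0)=f(0)^{\otimes N}$. In the rest of this section we assume $\eps/r\to\infty$, so that $N\pi r^2/\eps\to\alpha$. We treat in turn one particle, two particles, and $N$ particles over a short window.

\subsection{One and two particles}

The first lemma is a local invariance principle. Its proof uses Davydov's method of random shifts \cite{DLS,BD}.

\begin{lemma}\label{lem_smooth}
If $\eps\ell\to\sigma>0$, the law of a free path after $\ell$ steps from $z$ converges to $p_\sigma(z,\cdot)$ in total variation, uniformly in $z$.
\end{lemma}

\begin{proof}
Lift the path to ${\mathbb R}^2\times{\mathbb R}$. By Euclidean invariance we may take $z=0$. The state after $\ell$ steps is $\Psi^\eps(w^\eps)$, where $w^\eps$ is the piecewise constant heading and $\Psi^\eps(w)=(\int_0^{\eps\ell}e(w_s)\dd s,\,w_{\eps\ell})$. The limit state is $\Psi(w)$, where $w=\sqrt{2D}B$ and $\Psi$ has $\sigma$ in place of $\eps\ell$.

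Write $\xi(n)=\chi_nV_n+(1-\chi_n)W_n$ with independent variables. Here $\chi_n$ is a fair bit, and $V_n,W_n$ have densities $2\cos^2\pi u$ and $2\sin^2\pi u$ on $[-\frac12,\frac12]$. Divide $[0,\sigma)$ into $J$ equal intervals $I_j$. For $a\in{\mathbb R}^J$, add $2a_j\eps/\eta$ to $V_n$ whenever $n\eps\in I_j$. The square root of the density of $V_n$ belongs to $H^1({\mathbb R})$. By subadditivity of the squared Hellinger distance, the shift changes the law of the noise by at most $C(\ell|a|^2\eps^2/\eta^2)^{1/2}\le C|a|$ in total variation. It replaces $w^\eps$ by $w^\eps+\sum a_jh_j^\eps$, and $h_j^\eps(s)\to h_j(s)=|I_j\cap[0,s]|$ by the law of large numbers. By the Cameron--Martin formula, adding $\sum a_jh_j$ to $w$ also costs at most $C|a|$.

By Skorokhod's representation we may assume that $(w^\eps,h^\eps)\to(w,h)$ uniformly, almost surely. Then
$$H^\eps(a):=\Psi^\eps\Big(w^\eps+\sum a_jh_j^\eps\Big)\longrightarrow H(a):=\Psi\Big(w+\sum a_jh_j\Big)\quad\hbox{in }C^1_{\rm loc}({\mathbb R}^J).$$
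Let $x(s)=\int_0^se(w)$, and let $\bar x_j$ be its mean over $I_j$. We have $\partial_jH(0)=|I_j|\,((x(\sigma)-\bar x_j)^\perp,1)$. So $H'(0)$ has rank three unless the $\bar x_j$ are collinear. Almost surely the curve $x$ is not contained in a line, so the probability $\gamma_J$ of collinearity tends to $0$ as $J\to\infty$.

If $H'(0)$ has rank three, then by analyticity so has $H'(a)$ for almost every $a$. Near such a point, $H$ and $H^\eps$ are completed to diffeomorphisms by $J-3$ coordinates. The change of variables formula then shows that the images under $H^\eps$ of the uniform law on $\{|a|\le\beta\}$ converge in total variation to its image under $H$ (see also \cite{ABP}). Averaging over the paths, the upper limit of the distance in the statement is at most $C\beta+2\gamma_J$. Let $\beta\to0$ and then $J\to\infty$.
\end{proof}

With the help of an auxiliary uniform variable, we can therefore attach to each free path an event $R$, independent of the noise from step $\ell$ on, such that
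\begin{equation}\label{regular}
\P(R)\to1\ \hbox{ uniformly in }z,\qquad \P(R,\ Z(\ell)\in{\rm d}z')\le p_\sigma(z,z')\dd z' .
\end{equation}
Put $\bar n=\fl{1/(8\eps)}$. On $R$ the density of the path is bounded at all later steps, and $\bar nr^2\to0$. Hence, for each fixed $s>0$ and uniformly in the initial states,
\begin{equation}\label{noreturn}
\P\big(\hbox{two independent free paths have a contact at a step in }[s/\eps,\bar n]\big)\to0 .
\end{equation}

The next lemma says that a collision, together with all recollisions of the same pair, takes no kinetic time.

\begin{lemma}\label{lem_pair}
Consider two particles alone, in contact at step $0$, with headings that are not opposite. Let $n_*$ be their last contact up to step $\bar n$. Let $Z^*$ be the free path driven by $\xi_1$ from $(x_1(0),{\rm mid}(\theta_1(0),\theta_2(0)))$. Then $\eps n_*\to0$ and $\max_{1\le n\le\bar n}|z_1(n)-Z^*(n)|\to0$ in probability, uniformly in the initial states.
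\end{lemma}

\begin{proof}
Up to step $\bar n$ the separation is less than $1/2$, so we may work in the plane. Put
$$y_n=\frac{x_1(n)-x_2(n)}\eps,\qquad w_n=e(\theta_1(n))-e(\theta_2(n)),\qquad\varrho=\frac r\eps\to0 .$$
Then $y_{n+1}=y_n+w_{n+1}$, and contact means $|y_n|\le\varrho$. Almost surely the headings are never opposite. Let $\E_n$ denote expectation given the past at step $n$. At a contact, $\E_nw_{n+1}=0$ and $|w_{n+1}|\le\eta$. At any other step, $\E_nw_{n+1}=c_\eta w_n$ and $|w_{n+1}-w_n|\le\eta$, where $c_\eta=\E\cos\eta\xi=1-O(\eps)$.

\smallskip\noindent{\em Step 1: the time spent at short distance.} Let $\Phi(y)=(\varrho^2+|y|^2)^{1/2}$ and
$$\Delta_n=\Phi(y_{n+1})-\Phi(y_n)-\nabla\Phi(y_n)\cdot w_{n+1}\ge0 .$$
For $|y_n|\le2\varrho$, scaling and convexity give $\Delta_n\ge c\min(|w_{n+1}|^2/\varrho,|w_{n+1}|)$. Also $|w_{n+1}|\ge c\eta$ with conditional probability at least $1/2$. Thus $\E_n\Delta_n\ge c\eps/(\varrho+\eta)$ when $|y_n|\le2\varrho$.

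Define $\Lambda_n=\Phi(y_n)-\sqrt2\varrho$ at a contact, and $\Lambda_n=\Phi(y_n)-\Phi(y_{n-1})$ otherwise. Then $|\Lambda_n|\le2$, and in both cases
$$\Lambda_{n+1}\ge\Phi(y_{n+1})-\max(\Phi(y_n),\sqrt2\varrho).$$
If $n$ is a contact, the maximum is $\sqrt2\varrho$, and so $\Lambda_{n+1}-\Lambda_n\ge\Delta_n+\nabla\Phi(y_n)\cdot w_{n+1}$. If not, the maximum is $\Phi(y_n)$, and $\Lambda_n\le\nabla\Phi(y_n)\cdot w_n$ by convexity. In this case $\Lambda_{n+1}-\Lambda_n\ge\Delta_n+\nabla\Phi(y_n)\cdot(w_{n+1}-w_n)$. Hence $\E(\Lambda_{n+1}-\Lambda_n)\ge\E\Delta_n-C\eps$. Summing gives $\sum_{n<\bar n}\E\Delta_n\le C$, and therefore
\begin{equation}\label{near}
\eps\,\E\,\#\{n<\bar n:\ |y_n|\le2\varrho\}\le C(\varrho+\eta).
\end{equation}

\smallskip\noindent{\em Step 2: the relative velocity grows.} Fix $\gamma\in(0,1)$. Let $n_\gamma$ be the minimum of $\bar n$ and the first $n\ge1$ with $|w_n|>\gamma$. For a unit vector $a$, the convex function $\Phi_a(y)=(|a\cdot y|-\varrho)_+$ has the subgradient $s_na$ at $y_n$, where $s_n={\rm sign}(a\cdot y_n)\one\{|a\cdot y_n|>\varrho\}$. The increments $u_n=\Phi_a(y_n)-\Phi_a(y_{n-1})$ therefore satisfy
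$$u_{n+1}-u_n\ge s_n\,a\cdot(w_{n+1}-w_n),\qquad|u_n|\le|w_n| .$$
It follows that, for small $\eps$,
$$M_a:=\sum_{1\le n<n_\gamma}s_n\,a\cdot(w_{n+1}-c_\eta w_n)\le C\gamma .$$
Since $s_n=0$ at contacts, $M_a$ is a sum of at most $\bar n$ martingale differences of size $O(\eta)$. So $\E M_a=0$ and $\E M_a^4\le C$. The one-sided bound gives $\E|M_a|\le C\gamma$, and H\"older's inequality gives $\E M_a^2\le C\gamma^{2/3}$. On the other hand, the conditional variance of the $n$th term is at least $c\eps s_n^2\,(a\cdot e(\theta_1(n))^\perp)^2$.

Take three directions $a$ at angles $0,\pi/3,2\pi/3$. For any unit vector $b$, at least two of them satisfy $|a\cdot b|\ge1/2$. So when $|y_n|>2\varrho$, one of them has both $s_n^2=1$ and $|a\cdot e(\theta_1(n))^\perp|\ge1/2$. Adding the three variances and using (\ref{near}), we find
\begin{equation}\label{escape}
\E\,\eps n_\gamma\le C(\varrho+\eta+\gamma^{2/3}).
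\end{equation}

\smallskip\noindent{\em Step 3: there is no return.} Fix $s>0$ and put $j=\lceil s/\eps\rceil$. Consider the stopping times up to $\bar n$ at which exactly $j$ steps without contact have elapsed since the last contact. There are at most $1/s$ of them. Apply (\ref{noreturn}) at each. With probability $1-o(1)$, any two consecutive contacts up to $\bar n$ are then at most $2j$ steps apart.

Between consecutive contacts, the difference of the headings is an increment of the random walk $\eta\sum(\xi_1-\xi_2)$. If $s$ is small, then with probability close to one all its increments over at most $2j$ steps are less than $\gamma$. On these events $n_*\le n_\gamma$. Let $\eps\to0$, then $s\to0$, then $\gamma\to0$. By (\ref{escape}), $\eps n_*\to0$ in probability.

On the same events (\ref{pair}) applies. It shows that the headings of $z_1(n)$ and $Z^*(n)$ differ by $\frac\eta2|\sum_{l<n'}(\xi_1(l)-\xi_2(l))|$ for some $n'\le n_*$. This tends to $0$ in probability, uniformly in $n$. The positions are obtained by summation.
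\end{proof}

\subsection{One time window}\label{subsec_window}

Fix $M$, a time $\tau<1/16$ which is small in terms of $M,\alpha,D$, and $\sigma\in(0,\tau^2]$. Let $\ell=\fl{\sigma/\eps}$ and $\eps m\to\tau$. In this subsection the initial configuration is {\em deterministic}. We assume only that a given set of labels $G$ satisfies
\begin{equation}\label{dominated}
\frac1N\sum_{i\in G}\delta_{z_i(0)}\to g(z)\dd z\quad\hbox{weakly},\qquad0\le g\le M .
\end{equation}
Constants $C$ depend only on $M,\alpha,D$. Constants $C_\sigma$ may also depend on $\sigma$. Let $L_i$ and $U_i$ be the events that particle $i$ has a contact before step $\ell$ and before step $m$, respectively. Put
$$b=1-\frac{|G|}N,\qquad\lambda=\frac1N\sum_{i\in G}\P(L_i).$$

For $i\in G$ let $R_i$ be the event (\ref{regular}). We call the noise and the auxiliary variable of a particle its {\em data}. For distinct $i,j\in G$ put
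$$E_{ij}=R_i\cap R_j\cap\{|X_i(n)-X_j(n)|\le r\hbox{ for some }\ell\le n<m\},\qquad d_i=\sum_{j}\one_{E_{ij}} .$$
Let $(Z_i^{ij},Z_j^{ij})$ be the two-particle dynamics started at step $\ell$ from $(Z_i(\ell),Z_j(\ell))$. Sums over $i,j$ below run over distinct elements of $G$.

A particle $i\in G$ is {\em clean} in either of two cases:
\begin{itemize}
\item[(a)] $R_i$ holds, $d_i=0$, and $U_i$ fails;
\item[(b)] $d_i=1$ and, for the $j$ such that $E_{ij}$ holds, both $L_i$ and $L_j$ fail and neither $i$ nor $j$ has a contact with a third particle before step $m$.
\end{itemize}
We compare the two measures
$$\mu^\eps=\frac1N\sum_{i\ {\rm clean}}\delta_{z_i(m)},\qquad
\nu^\eps=\frac1N\sum_{i}\Big[\delta_{Z_i(m)}+\sum_j\one_{E_{ij}}\big(\delta_{Z_i^{ij}(m)}-\delta_{Z_i(m)}\big)\Big].$$
For a clean particle the bracket equals $\delta_{z_i(m)}$.

We first record some bounds. Let $q_i$ be the density of $Z_i(\ell)$ on $R_i$. Since $p_\sigma$ is smooth, $N^{-1}\sum_ip_\sigma(z_i(0),\cdot)\to S_\sigma g$ uniformly. Hence, for small $\eps$,
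\begin{equation}\label{q}
q_i\le C_\sigma,\qquad\frac1N\sum_iq_i\le M+1,\qquad\frac1N\sum_iq_i\to S_\sigma g\ \hbox{ in }L^1 .
\end{equation}
For $n\ge\ell$ and $y\in{\mathbb T}^2$ define the deterministic functions
\begin{align*}
h_{i,n}(y)&=\P\big(R_i,\ |X_i(n)-y|\le r\big),\\
h_{ij,n}(y)&=\P\big(E_{ij},\ X_i^{ij}(n)\hbox{ or }X_j^{ij}(n)\hbox{ lies within $r$ of }y\big).
\end{align*}
For a finite family $Y$ of points we write $h(Y)=\sum_{y\in Y}h(y)$. We have
\begin{align}
h_{i,n}&\le C_\sigma\eps/N,&\sum_ih_{i,n}&\le C\eps,\label{h1}\\
\P(E_{ij}\,|\,\hbox{data of }i)&\le C_\sigma/N,&\sum_j\P(E_{ij}\,|\,\hbox{data of }i)&\le C\tau,\label{h2}\\
h_{ij,n}&\le C_\sigma\eps/N^2,&\sum_{i,j}h_{ij,n}&\le C\tau\eps.\label{h3}
\end{align}
Indeed, free motion preserves the upper bounds in (\ref{q}), which gives (\ref{h1}). Summing (\ref{h1}) along the path of $i$ gives (\ref{h2}). For (\ref{h3}), use (\ref{q}) to replace the law of the pair at step $\ell$ by a multiple of Lebesgue measure on ${\mathbb X}^2$. The pairs which meet before step $m$ have measure at most $Cmr^2\le C\tau/N$. By translation invariance, requiring in addition that a given member be within $r$ of $y$ at step $n$ multiplies this measure by exactly $\pi r^2$.

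Given the data of $i$, the events $E_{ij}$ are independent. Thus
\begin{equation}\label{degree}
\E d_i\le C\tau,\qquad\E\,d_i(d_i-1)\le C\tau^2 .
\end{equation}

The following lemma is the main estimate. It is essential that the constant in (\ref{cavity}) does not depend on $\sigma$, and that $b$ is multiplied by $\tau$.

\begin{lemma}\label{lem_cavity}
We have
\begin{align}
\E\|\mu^\eps-\nu^\eps\|&\le C(\tau b+\tau^2+\lambda)+o(1),\label{cavity}\\
\frac1N\sum_i\P(U_i)&\le C(\tau+\lambda)+o(1).\label{touched}
\end{align}
Moreover, for every $\sigma'\in(0,\tau)$,
\begin{equation}\label{nextlayer}
\frac1N\,\E\,\#\big\{\hbox{clean particles with a contact in }[m,m+\fl{\sigma'/\eps})\big\}\le C_\sigma\sigma'+o(1).
\end{equation}
\end{lemma}

\begin{proof}
{\em Step 1: removing one particle.} Let $V_i=R_i\cap\{d_i=0\}\cap U_i$ and $v=N^{-1}\sum_i\P(V_i)$. Call a particle $k$ {\em exposed at step $n$} if $k\notin G$, or $R_k$ fails, or $k$ has had a contact before step $n$. Let $B(n)$ be the family of positions at step $n$ of the exposed particles. By (\ref{degree}), for $n\le m$,
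\begin{equation}\label{exposed}
\E|B(n)|\le N\big(b+C\tau+v+o(1)\big).
\end{equation}
Let $B^i(n)$ be the corresponding family in the system without $i$. It is measurable with respect to the $\sigma$-field ${\cal G}_i$ generated by the data of the other particles.

Suppose that $R_i$ holds, $d_i=0$, and the first contact of $i$ occurs at a step $n\in[\ell,m)$. Then $X_i(n)$ is within $r$ of $B^i(n)$. Indeed, a particle $k$ which is not exposed is on its free path, and contact with it would imply $E_{ik}$. Define
$$a_i(n)=\P(i\hbox{ has no contact before step }n\,|\,{\cal G}_i),\qquad\lambda_i=\P(L_i\cup R_i^c\,|\,{\cal G}_i),$$
$$H_i=\sum_{\ell\le n<m}\one\{a_i(n)\ge\tfrac12\}\,h_{i,n}(B^i(n)).$$
The sequence $a_i(n)$ is nonincreasing. If $a_i(m)\ge\frac12$, the observation above gives $\P(V_i|{\cal G}_i)\le\lambda_i+H_i$. Otherwise let $n$ be the first step with $a_i(n)<\frac12$. The same observation gives
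$$\tfrac12<1-a_i(n)\le\lambda_i+H_i+\E(d_i|{\cal G}_i).$$
So in both cases
\begin{equation}\label{Vi}
\P(V_i|{\cal G}_i)\le5(\lambda_i+H_i)+16\,\big(\E(d_i|{\cal G}_i)\big)^2 .
\end{equation}
The variable $\E(d_i|{\cal G}_i)=\sum_j\P(E_{ij}\,|\,\hbox{data of }j)$ is a sum of independent terms bounded by $C_\sigma/N$. Its second moment is thus at most $C\tau^2+o(1)$.

To estimate $H_i$ we put particle $i$ back. If $i$ has no contact before step $n$, then $B^i(n)$ is a subfamily of $B(n)$. Since $\one\{a_i(n)\ge\frac12\}\le2a_i(n)$,
$$\E H_i\le2\sum_{\ell\le n<m}\E\big[\one\{i\hbox{ has no contact before }n\}\,h_{i,n}(B^i(n))\big]\le2\sum_{\ell\le n<m}\E\,h_{i,n}(B(n)).$$
The family $B(n)$ does not depend on $i$. We may therefore sum over $i$ using the second bound in (\ref{h1}). With (\ref{exposed}) and (\ref{Vi}), this gives $v\le5\lambda+C\tau(b+\tau+v)+o(1)$. As $\tau$ is small,
\begin{equation}\label{v}
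v\le C(\tau b+\tau^2+\lambda)+o(1).
\end{equation}
Since $U_i\subset V_i\cup R_i^c\cup\{d_i\ge1\}$, we obtain (\ref{touched}).

\smallskip\noindent{\em Step 2: removing two particles.} Let $Y(n)$ and $Y^{ij}(n)$ be the families of all positions at step $n$ in the full system and in the system without $i,j$. Let $W_{ij}$ be the event that $E_{ij}$ holds and that $X_i^{ij}(n)$ or $X_j^{ij}(n)$ is within $r$ of $Y^{ij}(n)$ for some $n\in[\ell,m)$. Let $a_{ij}$ be the probability of $U_i^c\cap U_j^c$ given the data of the other particles. It is independent of $E_{ij}$, and $\P(a_{ij}<\frac12)\le2\P(U_i)+2\P(U_j)$. On $U_i^c\cap U_j^c$ we have $Y^{ij}(n)\subset Y(n)$. Therefore
\begin{align*}
\P(W_{ij})&\le\P(E_{ij})\,\P(a_{ij}<\tfrac12)+2\sum_{\ell\le n<m}\E\big[a_{ij}\,h_{ij,n}(Y^{ij}(n))\big]\\
&\le2\,\P(E_{ij})\big(\P(U_i)+\P(U_j)\big)+2\sum_{\ell\le n<m}\E\,h_{ij,n}(Y(n)).
\end{align*}
By (\ref{h2}), (\ref{h3}) and (\ref{touched}), $N^{-1}\sum_{i,j}\P(W_{ij})\le C\tau(\tau+\lambda)+o(1)$.

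\smallskip\noindent{\em Step 3: counting.} If $i\in G$ is not clean, then $R_i$ fails, or $d_i\ge2$, or $V_i$ holds, or one of $W_{ij}$ and $E_{ij}\cap(L_i\cup L_j)$ holds for some $j$. For the last case, note that
$$\sum_{i,j}\one_{E_{ij}\cap(L_i\cup L_j)}\le2\sum_id_i\one_{L_i}\le2\sum_i\big(\one_{L_i}+d_i(d_i-1)\big).$$
The $i$th bracket in $\nu^\eps$ has norm at most $1+2d_i\le3+2d_i(d_i-1)$. Now (\ref{cavity}) follows from (\ref{degree}), (\ref{v}) and Step 2.

\smallskip\noindent{\em Step 4: the steps after $m$.} Consider the first contact in $[m,m+\fl{\sigma'/\eps})$ of a clean particle or, in case (b), of its pair. In case (a), the free path of $i$ meets the system without $i$. By the first bound in (\ref{h1}), this has probability at most $C_\sigma\sigma'$. In case (b), a contact with a third particle has probability at most $C_\sigma\sigma'/N$ for each pair, by the first bound in (\ref{h3}). There remain the contacts between $Z_i^{ij}$ and $Z_j^{ij}$. Pairs which first meet in the last $\fl{\sigma'/\eps}$ steps before $m$ contribute at most $C\sigma'$ to (\ref{nextlayer}), by (\ref{h1}). For the other pairs, Lemma \ref{lem_pair} applied at the first meeting bounds the probability by $o(1)\,\P(E_{ij})$. Summing gives (\ref{nextlayer}).
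\end{proof}

The measure $\nu^\eps$ involves only one- and two-particle motions, and its limit can be computed.

\begin{lemma}\label{lem_lln}
For every Lipschitz function $\varphi$ on ${\mathbb X}$, $\langle\nu^\eps,\varphi\rangle\to\langle\nu,\varphi\rangle$ in $L^2$, where
$$\nu=S_\tau g+\alpha\int_\sigma^\tau S_{\tau-s}Q(S_sg)\dd s .$$
\end{lemma}

\begin{proof}
The average $N^{-1}\sum_i\varphi(Z_i(m))$ has independent terms and converges to $\langle S_\tau g,\varphi\rangle$. The rest is $N^{-1}\sum_{i,j}\zeta_{ij}$, with $\zeta_{ij}=\one_{E_{ij}}[\varphi(Z_i^{ij}(m))-\varphi(Z_i(m))]$. Terms with disjoint indices are independent, so its variance is at most $CN^{-2}\|\varphi\|_\infty^2\sum_i\E d_i^2\to0$. It remains to compute its mean.

Write $\E\zeta_{ij}=\iint q_i(z)q_j(z')K(z,z')\dd z\dd z'$, where $K$ is the expected effect on $\varphi$ of the interaction of two particles which are at $z,z'$ at step $\ell$. The integral of $|K|$ in either variable is $O(1/N)$. By (\ref{q}), the mean is $N\iint S_\sigma g(z)\,S_\sigma g(z')K(z,z')\dd z\dd z'+o(1)$.

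Decompose $K$ according to the step $n\in[\ell,m)$ of first contact. If the states at that step are $(x,\theta)$ and $(x',\theta')$, Lemma \ref{lem_pair} and Donsker's theorem show that the conditional expected effect is
\begin{equation}\label{effect}
S^*_{\eps(m-n)}\varphi\,(x,{\rm mid}(\theta,\theta'))-S^*_{\eps(m-n)}\varphi\,(x,\theta)+o(1),
\end{equation}
uniformly in $n$ and in the states.

We claim that (\ref{effect}) may be summed over all contacts of the free paths, and not only the first, with an error $o(1)$. To bound the error, replace the two densities at step $\ell$ by the constant $M$. The number of contacts in $[\ell,m)$ other than the first equals the number other than the last. Since $Nmr^2$ is bounded, it suffices to show that a contact with independent uniform headings is followed by another with probability $o(1)$.

With probability $1-O(\gamma)$ the relative velocity at such a contact has norm at least $\gamma$. If $s$ is small, then with probability at least $1-\gamma$ it changes by less than $\gamma/2$ in the next $s/\eps$ steps. After $k$ of these steps, $k\ge1$, the distance is at least $k\eps\gamma/2-r$, which exceeds $r$ because $\eps/r\to\infty$. Later contacts are excluded by (\ref{noreturn}). This proves the claim.

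Finally, a free particle with the smooth density $S_\sigma g$ at step $\ell$ has density $S_{\eps n}g+o(1)$ at step $n$, uniformly. This follows from Donsker's theorem for the reversed walk. Integration over $|x-x'|\le r$ produces the factor $N\pi r^2\sim\alpha\eps$. The sum over $n$ is then a Riemann sum for $\alpha\int_\sigma^\tau\langle Q(S_sg),S^*_{\tau-s}\varphi\rangle\dd s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}

Let $M$ be a bound for $f$ on $[0,T]$. Fix $t\in(0,T]$ and a large integer $P$. Put $\tau=t/P$, $n_p=\fl{p\tau/\eps}$ and $f_p=f(p\tau)$. For $0\le p\le P$ we construct a random set of labels $G_p$. It is determined by the past at step $n_p$ and by auxiliary variables, and has the following properties.
\begin{itemize}
\item[(H1)] The bounded Lipschitz distance from $N^{-1}\sum_{i\in G_p}\delta_{z_i(n_p)}$ to $\{g:0\le g\le f_p\}$ is bounded by a deterministic sequence tending to $0$.
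\item[(H2)] $\displaystyle\lim_{\sigma\to0}\limsup_{\eps\to0}\frac1N\,\E\,\#\{i\in G_p\hbox{ with a contact in }[n_p,n_p+\fl{\sigma/\eps})\}=0$.
\item[(H3)] The numbers $b_p=\limsup_{\eps\to0}\E(1-|G_p|/N)$ satisfy $b_0=0$ and $b_{p+1}\le(1+C\tau)b_p+C\tau^2$.
\end{itemize}

\noindent{\em Thinning.} Divide ${\mathbb X}$, up to a null set, into finitely many open boxes $\Delta$. Given a set of particles at step $n_p$, let $\mu$ be the measure giving mass $1/N$ to each. In each box keep as many of them as possible, but at most $N\int_\Delta f_p$. The resulting measure is within the mesh size of $\{0\le g\le f_p\}$. Its mass is at least $1-{\cal D}_p(\mu)-\#\{\hbox{boxes}\}/N$, where
$${\cal D}_p(\mu)=\sum_\Delta\Big(\int_\Delta f_p-\mu(\Delta)\Big)_+ .$$
Suppose that $\limsup\E{\cal D}_p(\mu)\le\beta$ for every fixed partition. Letting the mesh tend to $0$ slowly enough with $\eps$, we obtain a set $G_p$ with (H1) and $b_p\le\beta$.

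\smallskip\noindent{\em The initial step.} Apply the thinning to all particles at step $0$. Chaos gives $b_0=0$. Given the system without particle $1$, the free path of $1$ has a bounded density at every step. So the probability that $1$ has a contact before step $\fl{\sigma/\eps}$ is $O(Nr^2\sigma/\eps)=O(\sigma)$. This gives (H2).

\smallskip\noindent{\em The induction.} By (H2), choose $\sigma\le\tau^2$ for which the upper limit there is at most $\tau^2$. Condition on the past at step $n_p$. Use the construction of Section \ref{subsec_window} with $G=G_p$ and $m=n_{p+1}-n_p$.

First consider a deterministic sequence of configurations which obeys the bound in (H1) and satisfies (\ref{dominated}). Then $g\le f_p$, so $\|f_p-g\|_1=\lim b$. The mild form of (\ref{bdg}) gives $\|f(p\tau+s)-S_sf_p\|_1\le Cs$. Using it again, with (\ref{lip}) and $\sigma\le\tau^2$, we get
$$\|f_{p+1}-\nu\|_1\le(1+C\tau)\|f_p-g\|_1+C\tau^2 .$$
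For a fixed partition and Lipschitz functions $0\le\varphi_\Delta\le\one_\Delta$,
$${\cal D}_{p+1}(\mu^\eps)\le\sum_\Delta\Big[\int(\one_\Delta-\varphi_\Delta)f_{p+1}+|\langle\nu-\nu^\eps,\varphi_\Delta\rangle|\Big]+\|f_{p+1}-\nu\|_1+\|\nu^\eps-\mu^\eps\| .$$
The integrals can be made arbitrarily small. Lemmas \ref{lem_cavity} and \ref{lem_lln} give
\begin{equation}\label{deficit}
\E{\cal D}_{p+1}(\mu^\eps)\le(1+C\tau)b+C(\tau^2+\lambda)+o(1).
\end{equation}

Every sequence of configurations obeying the bound in (H1) has a subsequence satisfying (\ref{dominated}). Hence the terms $o(1)$ in (\ref{touched}), (\ref{nextlayer}) and (\ref{deficit}) are uniform over these configurations, and we may average over the past. By the choice of $\sigma$, $\limsup\E\lambda\le\tau^2$. Define $G_{p+1}$ by thinning the clean particles. Then (H1) holds, (H2) follows from (\ref{nextlayer}), and (H3) follows from (\ref{deficit}).

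\smallskip\noindent{\em End of the proof.} By (H3), $b_p\le C_T\tau$ for all $p\le P$. By (H1), the expected bounded Lipschitz distance between $f(t)$ and the empirical measure of all particles at step $n_P$ is at most $2C_T\tau+o(1)$. Since $P$ is arbitrary, $F_N(t)$ is $f(t)$-chaotic. This holds for every $t\in[0,T]$.

To obtain convergence in total variation, consider the last window. By symmetry, (\ref{touched}) and the bound on $b_{P-1}$, the probability that one of the particles $1,\dots,k$ has a contact in $[n_{P-1},n_P)$ is at most $C_Tk\tau+o(1)$. Otherwise they follow their free paths during this window. Their joint law at step $n_{P-1}$ converges weakly to $f(t-\tau)^{\otimes k}$. By Lemma \ref{lem_smooth} and the continuity of $p_\tau$, the joint law of these free paths at step $n_P$ converges in total variation to $(S_\tau f(t-\tau))^{\otimes k}$. This is within $Ck\tau$ of $f(t)^{\otimes k}$. Letting $P\to\infty$ ends the proof.\qed

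\subsection{Application to the flocking threshold}

For data independent of $x$, Theorem \ref{thm_main} holds for all $T$. The behavior of (\ref{bdg}) then depends only on $\delta=D/\alpha$. The Fourier form of $Q_+$ used below is that of \cite{CCDW}, where a bifurcation is established for the model with noisy collisions.

\begin{proposition}\label{prop_threshold}
Let $\delta_c=4/\pi-1$. If $\delta>\delta_c$, every homogeneous solution of (\ref{bdg}) with bounded initial density converges exponentially fast in $L^2$ to the uniform density. If $0<\delta<\delta_c$, there is a continuous homogeneous stationary density which gives mass greater than $1/2$ to some half circle.
\end{proposition}

\begin{proof}
Rescale time so that $\alpha=1$. Put $a_k=\int e^{-ik\theta}f\dd\theta$ and $\Gamma(u)=\sin(\pi u)/(\pi u)$. The $k$th coefficient of $Q_+(f)$ is $\sum_j\Gamma(j-k/2)a_ja_{k-j}$. Thus, for $k\ge1$, we have $\dot a_k=-\lambda_ka_k+{\cal N}_k$, with $\lambda_k=1+\delta k^2-2\Gamma(k/2)$ and
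$${\cal N}_k=a_{k/2}^2\quad(k\hbox{ even}),\qquad{\cal N}_k=2\sum_{j\ne0\ {\rm even}}\Gamma(j-k/2)\,a_ja_{k-j}\quad(k\hbox{ odd}).$$

Let $\delta>\delta_c$, and note that $\delta_c>0.273$. Then $\lambda_1=\delta-\delta_c$ and $\lambda_2\ge2.09$. Also $\lambda_k\ge3.88$ for odd $k\ge3$, and $\lambda_k\ge5.36$ for even $k\ge4$. From $\lambda_5\ge7.57$, and $\lambda_k\ge\delta k^2$ for $k\ge7$, we get
$$\sum_{k\ge3\ {\rm odd}}\frac1{\lambda_k}\le\frac1{3.88}+\frac1{7.57}+\frac1{12\,\delta}<0.7 .$$
For odd $k$ we have $\sum_{j\ {\rm even}}(2j-k)^{-2}=\pi^2/8$. Since $|a_j|\le1$, the Cauchy--Schwarz inequality gives $|{\cal N}_k|^2\le4\sum_{j\ge2\ {\rm even}}|a_j|^2$. Consequently
$$\sum_{k\ge3}{\rm Re}\,\bar a_k\dot a_k\le\sum_{k\ge3}\Big(\frac{|{\cal N}_k|^2}{2\lambda_k}-\frac{\lambda_k}2|a_k|^2\Big)\le1.4\sum_{k\ge2\ {\rm even}}|a_k|^2+0.1\sum_{k\ge2}|a_k|^2-\sum_{k\ge3}\frac{\lambda_k}2|a_k|^2 .$$
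For the first mode,
$$\Big|\frac{3\pi}4{\cal N}_1+a_2\bar a_1\Big|\le\frac35\sum_{k\ge3}|a_k||a_{k-1}|\le0.3\,|a_2|^2+0.6\sum_{k\ge3}|a_k|^2 .$$
Let ${\cal V}=\frac{3\pi}4|a_1|^2+\sum_{k\ge2}|a_k|^2$. In $\dot{\cal V}$, the terms ${\rm Re}\,\bar a_1^2a_2$ coming from the first two modes cancel. The bounds above then give
$$\frac12\dot{\cal V}\le-\frac{3\pi}4(\delta-\delta_c)|a_1|^2-\frac14\sum_{k\ge2}|a_k|^2 ,$$
which proves the first assertion.

Let now $\delta<\delta_c$. The map $f\mapsto(1-\delta\partial_\theta^2)^{-1}Q_+(f)$ sends the closed convex set of even continuous probability densities continuously into a compact subset of itself. Its total fixed point index is therefore $1$. The uniform density is a fixed point in the relative interior. The derivative there has the eigenvalue $2\Gamma(k/2)/(1+\delta k^2)$ on $\cos k\theta$. This exceeds $1$ for $k=1$ and is less than $1$ for $k\ge2$. By the Leray--Schauder formula the index of this fixed point is $-1$, so there is another one.

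If this second density gave mass $1/2$ to every half circle, it would be $\pi$-periodic. Its odd coefficients would vanish. The relations $a_{2k}=a_k^2/(1+4\delta k^2)$ would then force it to be uniform, a contradiction.
\end{proof}

Since $\delta=\lim\eta^2/(24\pi\rho r^2)$, Theorem \ref{thm_main} turns this into a statement about the particles. The constant is the one predicted in \cite[eq.~(13)]{Ihle2}.

\begin{corollary}
Assume (\ref{scaling}) and $\eps/r\to\infty$. Start (\ref{vicsek}) from independent particles with a bounded density which does not depend on $x$.
\begin{itemize}
\item[(i)] If $\lim\eta^2/(\rho r^2)>24(4-\pi)$, then for every such density
$$\lim_{t\to\infty}\ \lim_{\eps\to0}\ \E\Big|\frac1N\sum_ie(\theta_i(\fl{t/\eps}))\Big|=0 .$$
\item[(ii)] If $\lim\eta^2/(\rho r^2)<24(4-\pi)$, there are such a density, a half circle and a number $c>1/2$ such that, at every kinetic time, the fraction of headings in this half circle converges to $c$ in probability.
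\end{itemize}
\end{corollary}

\section{Bound pairs and the failure of kinetic closure}\label{sec_fail}

\subsection{Statement}

We now suppose that $\eps/r$ has a finite limit, which may be $0$. For a probability measure $p$ on $\Sp$, start (\ref{vicsek}) from independent particles with law ${\rm d}x\otimes p$. By translation invariance, the one-particle law at step $\fl{t/\eps}$ has the form ${\rm d}x\otimes\Pi_t^\eps p$.

\begin{theorem}\label{thm_fail}
Assume (\ref{scaling}), and that $\eps/r$ converges to a limit in $[0,\infty)$.
\begin{itemize}
\item[(i)] For $t<1/(e\alpha)$ and bounded measurable $\varphi$, the variance of $N^{-1}\sum_i\varphi(z_i(\fl{t/\eps}))$ is $O(1/N)$.
\item[(ii)] If $p$ has a density, there is $c>0$ such that, for all small $t>0$,
$$\liminf_{\eps\to0}\P\big(\hbox{particle $1$ has a contact at step }\fl{t/\eps}\big)\ge ct .$$
\item[(iii)] For every small $t>0$ there are a smooth density $p$ and a continuous function $\varphi$ with the following property. Along any subsequence on which $\Pi_t^\eps p$ has a weak limit $p'$,
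$$\liminf\ \big(\langle\Pi_{2t}^\eps p,\varphi\rangle-\langle\Pi_t^\eps p',\varphi\rangle\big)>0 .$$
\end{itemize}
In particular, there is no semigroup $(T_t)$, on any class of laws containing the smooth densities, such that $\Pi_t^\eps p\to T_tp$ for all $p$ in the class and all $t>0$.
\end{theorem}

Part (i) says that chaos in Kac's sense holds for short times, along subsequences. Part (ii) says that it fails at the scale $r$: for independent uniform positions, the probability of a contact would be at most $N\pi r^2\to0$. Part (iii) says that these correlations affect the future of the one-particle distribution. No choice of collision kernel can therefore repair the Boltzmann equation.

\subsection{Preliminaries}

Let $n=\fl{s/\eps}$ and $\omega=N(\pi r^2+n{\cal A})$, so that $\omega\to\alpha s$. Let ${\cal C}_i$ be the connected component of $i$ in the graph of all contacts up to step $n$. The next lemma is a tree bound of the kind used in cluster expansions for dilute gases.

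\begin{lemma}\label{lem_tree}
We have $\P(|{\cal C}_1|=k)\le(e\omega)^{k-1}$. Moreover, for small $s$, uniformly in $p$ and in $|\varphi|\le1$,
\begin{equation}\label{expansion}
\langle\Pi_s^\eps p,\varphi\rangle=\E\varphi(\Theta_1(n))+{\cal K}_s(p,\varphi)+O(\omega^2).
\end{equation}
Here ${\cal K}_s(p,\varphi)=(N-1)\,\E[\varphi(\theta_1^{12}(n))-\varphi(\Theta_1(n))]$, and $\theta_1^{12}$ is the heading of $1$ in the subsystem $\{1,2\}$.
\end{lemma}

\begin{proof}
Go through the contacts in chronological order, breaking ties by a fixed rule. Keep those which join two different components. On ${\cal C}_1$ this produces a spanning tree whose edges are labelled by steps. Suppose that the edge $\{i,j\}$, with label $l$, joins the components $I$ and $J$. These have followed their own subsystems up to step $l$. So $i$ in the subsystem $I$ and $j$ in the subsystem $J$ are within distance $r$ at step $l$ and, if $l\ge1$, not at step $l-1$.

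For a given labelled tree, the conditions coming from the earlier edges in $I$ and in $J$ are independent. Each is invariant under translation of the corresponding subsystem. Integrating over the relative translation, the new condition has conditional probability at most $\pi r^2$ if $l=0$, and at most ${\cal A}$ if $l\ge1$. Summing over labels, trees and vertex sets gives
$$\P(|{\cal C}_1|=k)\le\binom{N-1}{k-1}k^{k-2}\Big(\frac\omega N\Big)^{k-1}\le(e\omega)^{k-1}.$$
The same integration shows that the probability that the free paths of $1$ and $j$ meet, while ${\cal C}_1\ne\{1,j\}$, is at most $(\omega/N)\cdot2\omega$. Now (\ref{expansion}) follows by splitting according to whether ${\cal C}_1$ has one, two or more elements.
\end{proof}

Given their initial headings and noises, two free paths meet with probability at most $\omega/N$. Hence
\begin{equation}\label{Klip}
|{\cal K}_s(p,\varphi)|\le2\omega,\qquad|{\cal K}_s(p,\varphi)-{\cal K}_s(\tilde p,\varphi)|\le4\omega\|p-\tilde p\| .
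\end{equation}
In the rest of this section, $o(t)$ and $o(1)$ refer to the limit $\eps\to0$ followed by $t\to0$.

\begin{lemma}\label{lem_bound}
Fix angles $a,a'$ with $0<|a-a'|<\pi$. Put $w=e(a')-e(a)$ and
$$\beta=\lim\frac N\eps\,|B(0,r)\setminus B(\eps w,r)|>0 .$$
Let $s\in\{t,2t\}$, $n=\fl{s/\eps}$ and $\gamma=t^{1/4}$. Consider two particles alone, with independent uniform positions which are independent of the initial headings. Let ${\cal E}$ be the event that their free headings stay within $\gamma$ of $a$ and $a'$ up to step $n$.

On ${\cal E}$, the probability of a contact by step $n$, given the initial headings and the noises, is $(\beta s+o(t))/N$, uniformly. The probability that ${\cal E}$ holds and that a contact is made and then lost by step $n$ is $o(t)/N$.
\end{lemma}

\begin{proof}
The limit $\beta$ exists and is positive, because the ratio of the area in its definition to ${\cal A}$ extends to a positive continuous function of $\eps/r\in[0,\infty)$. Note that ${\cal A}$ is of order $\eps r$, so $Nr$ is bounded. Contacts at step $0$ are negligible, since $N\pi r^2\to0$.

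The free relative position at step $k$ is $y-c_k$, where $y$ is uniform and, on ${\cal E}$, $c_k-c_{k-1}=\eps(w+O(\gamma))$. A first contact at step $k\ge1$ requires $y$ to lie in the lune $B(c_k,r)\setminus B(c_{k-1},r)$. This lune has area $(\beta+o(1))\eps/N$.

Conversely, let $y$ lie in the lune and put $u=y-c_{k-1}$. If $u\cdot w\ge C\gamma|u|$ with $C$ large enough, then $u\cdot(c_{k-1}-c_l)\ge0$ for all $l<k$. So $|y-c_l|\ge|u|>r$, and the contact is the first one. Every point of the lune satisfies $u\cdot(c_k-c_{k-1})>0$. The remaining points therefore lie in two sectors of angle $O(\gamma)$ of the annulus $r<|u|\le r+2\eps$, whose area is $O(\gamma\eps/N)$. Summing over $k$ proves the first assertion.

First contacts at a distance greater than $r-\gamma\eps$ have total probability at most $2\pi r\gamma\eps n=o(t)/N$. After any other first contact, and until contact is lost, the relative position is a martingale with steps bounded by $\eps\eta$. By Doob's inequality, it moves by more than $\gamma\eps$ with conditional probability at most $n\eta^2/\gamma^2=O(\sqrt t)$. This proves the second assertion.
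\end{proof}

\subsection{Proof of Theorem \ref{thm_fail}}

(i) Resample the initial state and the noise of particle $i$. Only the particles in the old or the new component of $i$ can change their trajectories. By Lemma \ref{lem_tree}, $\E|{\cal C}_i|^2$ stays bounded when $e\alpha t<1$. The Efron--Stein inequality gives the result.

\smallskip\noindent(ii) Almost surely the initial headings of two particles are neither equal nor opposite. Apply Lemma \ref{lem_bound} with these headings as $a,a'$, so that $\P({\cal E})=1-o(1)$. By Fatou's lemma, the subsystem $\{1,2\}$ is in contact at step $\fl{t/\eps}$ with probability at least $2ct/N$, for some $c>0$ and all small $t$. Sum over the partner of particle $1$. As in Lemma \ref{lem_tree}, third particles change the result by $O(t^2)$.

\smallskip\noindent(iii) We use the fact that the heading of a bound pair diffuses half as fast as that of a single particle. Let $p$ be a smooth density made of two beams, with mass $1/2$ within distance $t$ of each of $\pm\pi/4$. Let $\varphi(\theta)=\exp(-\theta^2/(2Dt))$ for $|\theta|\le\pi$. Let $\tilde p$ and $\tilde\varphi$ be the convolutions of $p$ and $\varphi$ with the wrapped Gaussian of variance $2Dt$. For fixed $V>0$, the mean of $\varphi$ under a Gaussian with center $O(t)$ and variance $VDt$ is $(1+V)^{-1/2}+o(1)$. For $\tilde\varphi$ it is $(3+V)^{-1/2}+o(1)$.

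We compute ${\cal K}_s$ for these laws and functions. With probability $1-o(1)$, both free headings stay within $t^{1/4}$ of their beam directions. The complementary event contributes $o(t)$, because the conditional probability of a meeting is $O(t/N)$. Near the beams, $\varphi$ and $\tilde\varphi$ are exponentially small in $1/t$. By (\ref{pair}), two particles from the same beam stay near it, so they also contribute $o(t)$.

With probability $1/2$ the particles come from different beams. Apply Lemma \ref{lem_bound} with $\{a,a'\}=\{\pm\pi/4\}$. Up to errors $o(t)/N$, the pair meets with probability $\beta s/N$, whatever its free headings, and stays in contact until step $n$. By (\ref{pair}), its heading is then $\frac12(\Theta_1+\Theta_2)(n)+O(\eta)$. As $\eps\to0$, this is Gaussian up to a shift $O(t)$. Its variance is $Ds$ for the initial law $p$, and $D(s+t)$ for $\tilde p$. Therefore
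\begin{equation}\label{three}
{\cal K}_{2t}(p,\varphi)=\frac{\beta t}{\sqrt3}+o(t),\qquad{\cal K}_t(p,\tilde\varphi)=\frac{\beta t}4+o(t),\qquad{\cal K}_t(\tilde p,\varphi)=\frac{\beta t}{2\sqrt3}+o(t).
\end{equation}
For the initial law $p$, the free term in (\ref{expansion}) is $o(t)$ for both test functions. So
$$\langle\Pi_{2t}^\eps p,\varphi\rangle=\frac{\beta t}{\sqrt3}+o(t),\qquad\langle p',\tilde\varphi\rangle=\frac{\beta t}4+o(t).$$
Passing to the limit in (\ref{expansion}) and (\ref{Klip}) with continuous test functions also gives $\|p'-\tilde p\|=O(t)$. Apply (\ref{expansion}) to the initial law $p'$. Its free term tends to $\langle p',\tilde\varphi\rangle$, and ${\cal K}_t(p',\varphi)={\cal K}_t(\tilde p,\varphi)+O(t^2)$ by (\ref{Klip}). With (\ref{three}), we conclude that
$$\langle\Pi_{2t}^\eps p,\varphi\rangle-\langle\Pi_t^\eps p',\varphi\rangle=\beta t\Big(\frac1{2\sqrt3}-\frac14\Big)+o(t),$$
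where the error is uniform in the choice of the subsequence. This is positive for small $t$.

Finally, a semigroup as in the statement would give $p'=T_tp$. Both $\Pi_{2t}^\eps p$ and $\Pi_t^\eps p'$ would then converge to $T_{2t}p$, which contradicts (iii).\qed

\section{Conclusion}\label{sec_conc}

In the scaling (\ref{scaling}), the Vicsek model has a Boltzmann limit exactly when its step is long compared with its interaction radius. The limit is the Maxwellian BDG equation, and it holds on the whole lifespan of a bounded solution. For shorter steps, a positive fraction of the particles is bound, and the one-particle distribution does not determine its own future.

We have not identified the limit for bounded $\eps/r$. Section \ref{sec_fail} suggests that it is an equation for clusters with their internal shapes, in the spirit of the coagulation and fragmentation models of \cite{PB}. The threshold found here concerns homogeneous data, with $t\to\infty$ taken after the kinetic limit. The invariant measure, and the global boundedness of inhomogeneous solutions of (\ref{bdg}), are not addressed by our results.

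\end{document}
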